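\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{mathptmx}
\usepackage{mathtools}
\usepackage{amsthm}
\usepackage{amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\A}{\mathcal{A}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{quest}{Question}
\theoremstyle{definition}
\newtheorem{defin}{Definition}
\newtheorem*{ext}{Extension}
\theoremstyle{remark}
\newtheorem*{note}{Note}
\newtheorem*{warning}{Warning}

\begin{document}

\title{Controlled Simplicity and Groups with No Smooth Actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In dimension one, diffeomorphism groups of different differentiability are distinguished by their finitely generated subgroups. We solve the corresponding problem in all higher dimensions for $C^r$ versus $C^\infty$. A single five-generator group acts faithfully on every manifold of dimension at least two, in class $C^r$ for every finite $r$, and has no faithful $C^\infty$ action on any compact manifold of any dimension. The same method proves Gromov's conjecture that random groups do not act smoothly on compact manifolds, in his expander model and in the density model with infinitely many lengths. The earlier result in this direction assumed an invariant volume. We also obtain a closed aspherical $4$-manifold whose fundamental group has no faithful smooth action on a compact manifold.

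The starting point is Freedman's controlled form of the simplicity trick, in which a prescribed transformation is assembled from conjugates of one small one. When the conjugators are short words, the trick magnifies microscopic features of a diffeomorphism into relations of a group. Exponentially many independent features can be recorded in this way, and a smooth action has room for only subexponentially many.
\end{abstract}

\maketitle

\section{Introduction}

An abstract group can know something about the differentiability of its actions. The classical example comes from Thurston's stability theorem \cite{thurston}. The fundamental group of the $(2,3,7)$ homology sphere acts on an interval by bilipschitz maps but, being perfect, has no nontrivial $C^1$ action there. This is the reason that the flat bundles built by Freedman in \cite{freedman} stop at the bilipschitz category. In dimension one the phenomenon is now known to recur at every finite degree of differentiability.

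\begin{thm}[Kim--Koberda \cite{kk}]\label{thm:kk}
Let $M$ be the circle or a compact interval and let $\alpha \geq 1$ be real. Some finitely generated subgroup of $\Diff^\alpha_+(M)$ admits no injective homomorphism to $\Diff^\beta_+(M)$ for any $\beta > \alpha$.
\end{thm}

Mann and Wolff \cite{mw} found a second approach. Both arguments depend on the order of the line, which lets one recover much of an action from the group; see \cite{kkbook} for an account of the subject. The problem in higher dimensions is whether $\Diff^r(M)$ and $\Diff^s(M)$ have the same finitely generated subgroups. We know of no earlier example, in any dimension $\geq 2$, of a finitely generated subgroup of $\Diff^2(M)$ which fails to embed in $\Diff^\infty(M)$.

Two kinds of obstruction that work in all dimensions are available for torsion-free groups. Brown, Fisher and Hurtado \cite{bfh} proved that a cocompact lattice in $\operatorname{SL}(N,\R)$, $N \geq 3$, has only finite $C^2$ actions on closed manifolds of dimension less than $N-1$. A group containing such lattices for every $N$ therefore acts faithfully on no closed manifold. Such a group has infinite cohomological dimension, and the obstruction treats $C^2$ and $C^\infty$ alike. The other kind concerns Gromov's conjecture that a random group has no smooth action on any compact manifold (see \cite{fisher}, \cite{fs}). Fisher and Silberman \cite{fs} established it for volume preserving actions, using the fixed point properties of the random groups of \cite{gromov}. The invariant volume is essential to their argument.

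This paper gives an obstruction of a third kind. It needs no invariant measure and no description of the action.

Manifolds are smooth and of positive dimension. Compact manifolds may be disconnected and may have boundary. The letter $r$ denotes a positive integer, $\Diff^r_c$ denotes compactly supported $C^r$ diffeomorphisms, and $[a,b] = aba^{-1}b^{-1}$. Generating sets are finite and closed under inverse.

\begin{defin}
The \emph{stretch} of an action $\rho$ on a Riemannian manifold $M$, with respect to a generating set $S$, is
\[
L(\rho) = \max_{s \in S}\ \sup_{x \in M} \|D_x\rho(s)\| \geq 1.
\]
\end{defin}

The idea we borrow is the \emph{simplicity trick} in the controlled form of \cite[\S3]{freedman}. Freedman fixes one homeomorphism $h$, supported near a fine net, and writes any desired holonomy as a product of conjugates of $h$ and $h^{-1}$ while keeping track of the size of the conjugators. The identities involved go back to Anderson, G.~M.~Fisher and Epstein \cite{anderson}, \cite{gfisher}, \cite{epstein}. We make two changes. The quantity we control is the \emph{word length} of the conjugators, and we allow $h$ to be switched on or off independently at each point of the net. A word of length about $6k$ then inspects any one of $2^k$ sites. It evaluates to a fixed element $z$ if $h$ is on at that site, and to the identity if $h$ is off. The switch settings have become relations.

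Now let the resulting group act in some other way, in class $C^r$ on an $n$-manifold, with stretch $L$ and with $z$ acting nontrivially. The $2^k$ settings can be read from the generators once these are known to accuracy about $L^{-6k}$. To that accuracy a $C^r$ map is described by roughly $L^{6kn/r}$ bits. For random settings this forces $L^{6n/r} \geq 2$, which no $C^\infty$ action can satisfy for all $r$.

\begin{warning}
The $C^r$ norms of a smooth action may grow arbitrarily fast with $r$. They affect only a multiplicative constant in the number of bits. The exponential rate involves the first derivative alone, and the argument rests on this distinction.
\end{warning}

The remaining ingredients also have precedents. The count of bits is the $\epsilon$-entropy of Kolmogorov and Tikhomirov \cite{kt}, which Kolmogorov applied to superpositions of smooth functions. A rate of the form $\frac{n}{r}\log L$, disappearing in class $C^\infty$, is familiar from Yomdin's theorem \cite{yomdin}. Storing infinitely many elements in one generator and retrieving them by commutators is a device of B.~H.~and H.~Neumann \cite{nn}, and infinite products of small bumps are central to \cite{kk}. Kozma and Lubotzky \cite{kl} played a count of representations against random relators in the linear setting.

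\section{Theorems and Questions}

Theorem \ref{thm:main} separates $C^\infty$ from all the finite classes at once, and Theorem \ref{thm:abelian} strengthens the conclusion for a group depending on $r$. In Theorem \ref{thm:random} the relations are supplied by chance, and in Theorem \ref{thm:aspherical} by an algorithm.

\begin{thm}\label{thm:main}
There is a torsion-free group $\Gamma$ with five generators, and an element $z \neq 1$ of $\Gamma$, with the following properties.
\begin{enumerate}
\item[(a)] Let $M$ be the circle or any Riemannian manifold of dimension at least $2$. For every $r$ there is an injective homomorphism $\rho_r \colon \Gamma \to \Diff^r_c(M)$. It can be chosen with $L(\rho_r) \leq e^{Cr}$, where $C$ depends only on $M$.
\item[(b)] If $\rho$ is a $C^r$ action of $\Gamma$ on a compact Riemannian $n$-manifold and $\rho(z) \neq \id$, then $L(\rho) \geq 2^{r/(6n)}$.
\end{enumerate}
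In particular $z$ acts trivially in every $C^\infty$ action of $\Gamma$ on a compact manifold.
\end{thm}

Thus, on a given compact manifold as in (a), the least possible value of $\log L$ for a faithful $C^r$ action grows linearly with $r$. The last conclusion also covers compactly supported actions on open manifolds, since a finite generating set is supported in a compact submanifold.

\begin{ext}
The proof also gives a finitely generated torsion-free \emph{solvable} group which satisfies (b), and so has no faithful $C^\infty$ action on a compact manifold.
\end{ext}

\begin{thm}\label{thm:abelian}
For every $r$ there is a finitely generated nonabelian group $G_r$ which embeds in $\Diff^r_c(M)$ for every manifold $M$, and all of whose $C^\infty$ actions on compact manifolds have abelian image.
\end{thm}

\begin{note}
``Abelian'' cannot be replaced by ``trivial.'' By \cite{thurston}, a nontrivial finitely generated subgroup of $\Diff^1_c(\R)$ maps onto $\Z$.
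\end{note}

We turn to random groups. Fix $m \geq 2$ generators, and let $S$ be the set of $2m$ letters formed by them and their inverses. We consider two ways of choosing relators.

\smallskip
\noindent\emph{The density model with infinitely many lengths.} Fix $d > 0$ and an infinite set of lengths. For each length $\ell$ in the set, take $\lceil e^{d\ell} \rceil$ independent uniformly distributed words of length $\ell$. One may use either all words or reduced words.

\smallskip
\noindent\emph{Gromov's graph model.} Fix $j \geq 1$ and finite connected graphs $\Theta_i$, with all valences at least $3$, with $v_i \to \infty$ vertices, and with diameter at most $C_0 \log v_i$. Any family of expanders of bounded valence $\geq 3$ qualifies. Orient the edges and label them with independent uniformly distributed words of length $j$. The relators are the words read along closed paths.

\smallskip
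For suitable parameters these groups are infinite with positive probability \cite{gromov}, \cite{ollivier}, \cite{ad}. Our proof does not use this fact.

\begin{thm}\label{thm:random}
In either model, almost surely, every $C^\infty$ action of the random group on a compact manifold has image of order at most $2$. More precisely, there is $d > 0$ such that, almost surely, every $C^r$ action on a compact Riemannian $n$-manifold with image of order greater than $2$ has $L(\rho) \geq e^{dr/n}$.
\end{thm}

The exception is unavoidable, since the group maps onto $\Z/2$ when all relators have even length. The next theorem gives finitely presented examples of small dimension.

\begin{thm}\label{thm:aspherical}
There are a finite aspherical $2$-complex and a closed aspherical $4$-manifold whose fundamental groups have no faithful $C^\infty$ action on any compact manifold. Equivalently, no smooth flat bundle with compact fiber over either space has injective holonomy.
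\end{thm}

Our method needs $r$ to be large compared with the stretch, and it needs relators of unbounded length. It therefore does not answer the following questions.

\begin{quest}
Let $\dim M \geq 2$ and $2 \leq r < s < \infty$. Is there a finitely generated subgroup of $\Diff^r(M)$ which does not embed in $\Diff^s(M)$?
\end{quest}

\begin{quest}
Does the conclusion of Theorem \ref{thm:random} hold, with probability tending to $1$, for finitely presented random groups with relators of a single length?
\end{quest}

\section{Dynamics}

We use the simplicity trick in two forms.

\begin{lemma}\label{lm:trick}
Let $f$ be a diffeomorphism and $U$ an open set.
\begin{enumerate}
\item[(i)] Suppose $g$ and $t$ are supported in $U$, and $f$ agrees with $g$ on $U$. Then $[f,t] = [g,t]$.
\item[(ii)] Suppose $a$ and $b$ are supported in $U$, and $f(U) \cap U = \varnothing$. Then $[a,b] = [[a,f],b]$. In particular $[a,b]$ is a product of four conjugates of $f^{\pm 1}$ by words in $a$ and $b$.
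\end{enumerate}
\end{lemma}

\begin{proof}
In (i), $f = gf'$, where $f'$ is the identity on $U$ and so commutes with $t$. In (ii), $[a,f] = a \cdot fa^{-1}f^{-1}$, and the second factor is the identity on $U$. Apply (i).
\end{proof}

Next we count actions. Let $M$ be a compact Riemannian $n$-manifold with its path metric.\footnote{If $M$ is disconnected, put distinct components at a constant distance exceeding the diameter of every component. A diffeomorphism $f$ with $\|Df\| \leq L$, where $L \geq 1$, is then still $L$-Lipschitz.} For self-maps of $M$ put $\dist(f,g) = \sup_x \dist(f(x),g(x))$. This distance is unchanged when both maps are composed on the right with the same diffeomorphism.

Fix a smooth embedding $\iota \colon M \to \R^D$ and finitely many smooth embeddings $\kappa_i \colon [0,1]^n \to M$ whose images cover $M$. Let $F$ be the free group with a given symmetric set $S$ of letters. Denote by $\A(M,r,K,L)$ the set of homomorphisms $\rho \colon F \to \Diff^r(M)$ with $L(\rho) \leq L$ for which all partial derivatives of order $\leq r$ of the maps $\iota \circ \rho(s) \circ \kappa_i$, $s \in S$, are bounded by $K$.

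\begin{prop}\label{prop:count}
Fix $S$, $M$, $r$, $K$, $L$ and $0 < \eta < 1$. There is a constant $C$ such that, for every $\ell \geq 1$, the set $\A(M,r,K,L)$ can be divided into at most
\begin{equation}\label{eq:count}
\exp\big(C\, \ell^{\,n+1} L^{\ell n/r}\big)
\end{equation}
classes, in such a way that $\dist(\rho(w),\rho'(w)) \leq \eta$ whenever $\rho$ and $\rho'$ are in the same class and $w$ is a word of length at most $\ell$.
\end{prop}

\begin{proof}
All constants in this proof are independent of $\ell$. Given $0 < \delta < 1$, cut $[0,1]^n$ into $O(\delta^{-n/r})$ cubes of side at most $\delta^{1/r}$. For each $s$, each $i$ and each small cube, record the partial derivatives of order $< r$ of $\iota \circ \rho(s) \circ \kappa_i$ at one corner, rounded to a multiple of $\delta$. The logarithm of the number of possible records is $O(\delta^{-n/r}\log(2/\delta))$. Our classes are the sets of actions with a given record.

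Suppose $\rho$ and $\rho'$ have the same record. By Taylor's theorem, and because $\iota$ is bilipschitz, $\dist(\rho(s),\rho'(s)) \leq C_1\delta$ for all $s \in S$, with $C_1 \geq 1$. For any word $w$,
\[
\dist(\rho(sw),\rho'(sw)) \leq L \dist(\rho(w),\rho'(w)) + C_1\delta.
\]
By induction, $\dist(\rho(w),\rho'(w)) \leq C_1 \ell L^\ell \delta$ for words of length at most $\ell$. Take $\delta = \eta/(C_1 \ell L^\ell)$. Then $\delta^{-n/r} = O(\ell^n L^{\ell n/r})$ and $\log(2/\delta) = O(\ell)$, which gives (\ref{eq:count}).
\end{proof}

\begin{note}
Countably many of the sets $\A(M,r,K,L)$ suffice for all our purposes. There are only countably many compact manifolds up to diffeomorphism, and each has a countable $C^0$-dense set of Riemannian metrics. Fix such a list of Riemannian manifolds, with $\iota$ and $\kappa_i$ chosen for each. If a $C^r$ action on some compact Riemannian manifold has stretch strictly less than $L_0$, then it is smoothly conjugate to a member of $\A(M,r,K,L)$ with $M$ on the list, $K$ an integer, and $L < L_0$ rational.
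\end{note}

\section{The Local Models}

The model has three parts: a small group which can shrink one of its own elements, a pair of maps $p_0,p_1$ which carry that group to exponentially many sites, and a diffeomorphism $h$ which holds the switches.

An \emph{address of level $k$} is a word of length $k \geq 1$ in the letters $p_0$ and $p_1$, without inverses. There are $2^k$ of them. A \emph{setting} is a function $\epsilon$ assigning $\epsilon_\gamma \in \{0,1\}$ to every address $\gamma$. Its restriction to level $k$ is its \emph{table} at that level. We give the space of settings the fair coin measure.

\subsection*{The sites}
We need smooth compactly supported diffeomorphisms $p_0,p_1$ of a manifold $M_0$, and an open ball $B \subset M_0$, such that the balls $\gamma B$ are pairwise disjoint as $\gamma$ runs over the addresses, and lie in a compact set. There are two versions.

\emph{Model I.} Let $M_0 = \R^n$ with $n \geq 2$. Take two translations of the Poincar\'e ball which generate a Schottky group $P$. This group is free of rank two and acts freely and properly discontinuously, so a small ball $B$ has pairwise disjoint translates under \emph{all} of $P$. Each generator is the time-one map of a conformal vector field tangent to the unit sphere. Multiplying these fields by a bump function equal to $1$ near the closed unit ball gives $p_0$ and $p_1$. We also allow $M_0 = S^1$, with a Schottky subgroup of $\operatorname{PSL}(2,\R)$ and an arc $B$ inside a fundamental domain for its set of discontinuity.

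\emph{Model II.} Let $M_0 = \R$. Choose $p_0,p_1$ with $p_0(x) = x/3$ and $p_1(x) = (x+2)/3$ on $[0,1]$, and let $B = (1/3,2/3)$. The intervals $\gamma B$ are distinct gaps of the Cantor set.

\subsection*{The small group}
For a transcendental number $\mu > 1$, the affine maps $c(y) = y+1$ and $t(y) = y/\mu$ generate the group $H = \Z[\mu^{\pm 1}] \rtimes \Z$. As a group with two marked generators, $H$ is the wreath product $\Z \wr \Z$ and does not depend on $\mu$. Put
\[
c_k = t^k c\, t^{-k}, \qquad z = [c,t].
\]
These are the translations by $\mu^{-k}$ and by $1 - \mu^{-1} \neq 0$.

We give $H$ compact support by the flattening trick of M\"uller and Tsuboi (see \cite{kkbook}). Choose an increasing diffeomorphism $\theta \colon (0,1) \to \R$ equal to $-\exp(e^{1/x})$ near $0$ and to $\exp(e^{1/(1-x)})$ near $1$. The fields $\partial_y$ and $y\partial_y$ pull back to $X = (1/\theta')\partial_x$ and $Y = (\theta/\theta')\partial_x$. Near $0$ their coefficients are
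\[
x^2 e^{-1/x}\exp(-e^{1/x}) \qquad\text{and}\qquad -x^2 e^{-1/x},
\]
and similarly near $1$. So both fields extend smoothly by zero. Transplant them to the radial segments of a closed shell $S^{n-1} \times [0,1] \subset B$, or to a closed subinterval of $B$ if $n = 1$.

Now $H$ acts faithfully and smoothly on $M_0$ with support in $B$. The element $c_k$ is the time-$\mu^{-k}$ map of $X$, and $t$ is the time-$(-\log\mu)$ map of $Y$. The fields $X$ and $Y$ do not depend on $\mu$.

\subsection*{The switches}
Let $\Lambda \geq 1$ bound the first derivatives of $p_0^{\pm 1}$ and $p_1^{\pm 1}$, and write $|V|_j = \sup \|D^jV\|$ for a vector field $V$.

\begin{lemma}\label{lm:field}
Suppose $\mu > (2\Lambda)^{r+1}$. For any setting $\epsilon$, the sum
\[
W = \sum_{k \geq 1}\ \sum_{\gamma \text{ of level } k} \epsilon_\gamma\, \mu^{-k}\, \gamma_* X
\]
is a compactly supported $C^r$ vector field, and $|W|_1$ is bounded independently of $r$, $\mu$ and $\epsilon$.
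\end{lemma}

\begin{proof}
For $p = p_0$ or $p_1$ we have $p_*V = (Dp \cdot V) \circ p^{-1}$, so the chain rule gives
\[
|p_*V|_j \leq \Lambda^{j+1}|V|_j + C_j \sum_{i<j} |V|_i.
\]
Induction on $j$, and for fixed $j$ on $k$, yields $|\gamma_*X|_j \leq C_j'(2\Lambda)^{(j+1)k}$ for addresses of level $k$. The summands of $W$ have disjoint supports. Hence the inner sum has $C^r$ norm $O\big(((2\Lambda)^{r+1}/\mu)^k\big)$, and the series converges in $C^r$. Since $\mu > (2\Lambda)^2$, disjointness also gives $|W|_1 \leq C_1'$.
\end{proof}

Let $h \in \Diff^r_c(M_0)$ be the time-one map of $W$. For an address $\gamma$ of level $k$, it agrees on $\gamma B$ with $\gamma c_k^{\epsilon_\gamma}\gamma^{-1}$. Off the union of these balls it is the identity. In the five letters $p_0,p_1,c,t,h$, form the word
\begin{equation}\label{eq:word}
w_\gamma = t^{-k}\,[\gamma^{-1}h\gamma,\ t]\,t^k,
\end{equation}
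of length $6k+4$. It is a conjugate of $h$ times a conjugate of $h^{-1}$, with conjugators of length at most $2k+1$. On $B$ the map $\gamma^{-1}h\gamma$ agrees with $c_k^{\epsilon_\gamma}$, so Lemma \ref{lm:trick}(i) gives $w_\gamma = t^{-k}[c_k^{\epsilon_\gamma},t]t^k = [c^{\epsilon_\gamma},t]$. That is,
\begin{equation}\label{eq:rel}
w_\gamma = z^{\epsilon_\gamma} \qquad \text{for every address } \gamma.
\end{equation}
These relations hold in both models. They involve neither $\mu$ nor $r$.

\section{Proofs}

Theorems \ref{thm:main} and \ref{thm:abelian} both depend on the following proposition, in which $F$ is the free group on $p_0,p_1,c,t,h$ and $z$ is the word $[c,t]$.

\begin{prop}\label{prop:setting}
Almost every setting $\epsilon$ has the following property. If $\rho$ is a $C^r$ action of $F$ on a compact Riemannian $n$-manifold which satisfies the relations \textup{(\ref{eq:rel})}, and $\rho(z) \neq \id$, then $L(\rho) \geq 2^{r/(6n)}$.
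\end{prop}

\begin{proof}
Fix $M$, $r$, $K$, $0 < \eta < 1$ and $L < 2^{r/(6n)}$. Let $\A'$ consist of those $\rho \in \A(M,r,K,L)$ with $\dist(\rho(z),\id) > \eta$. Apply Proposition \ref{prop:count} with $\ell = 6k+4$. Since $L^{6n/r} < 2$, the number of classes is $\exp(o(2^k))$ as $k \to \infty$.

Suppose $\rho,\rho' \in \A'$ lie in one class and satisfy the relations of level $k$ for tables $\epsilon$ and $\epsilon'$ respectively. If the tables differ, we may assume that $\epsilon_\gamma = 1$ and $\epsilon'_\gamma = 0$ for some $\gamma$. Then
\[
\dist(\rho(z),\id) = \dist(\rho(w_\gamma),\rho'(w_\gamma)) \leq \eta,
\]
which is false. So each class accounts for at most one of the $2^{2^k}$ tables. The probability that some member of $\A'$ satisfies the relations of level $k$ is therefore at most $\exp(o(2^k))\,2^{-2^k}$, which tends to $0$.

Hence, for almost every $\epsilon$, no member of $\A'$ satisfies all of (\ref{eq:rel}). By the Note in Section 3, countably many choices of $(M,r,K,L,\eta)$ cover all the actions to be excluded.
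\end{proof}

Fix one setting $\epsilon$ as in Proposition \ref{prop:setting}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be the free group on $p_0,p_1$. Form the unrestricted wreath product $H^P \rtimes P$, where $H^P$ is the group of all functions $f \colon P \to H$ and $(\gamma f\gamma^{-1})(x) = f(\gamma^{-1}x)$. It is torsion-free, since $H$ and $P$ are. Identify $H$ with the functions supported at $1 \in P$. Define $h \in H^P$ by $h(\gamma) = c_k^{\epsilon_\gamma}$ if $\gamma$ is an address of level $k$, and $h(\gamma) = 1$ otherwise. Put
\[
\Gamma = \langle p_0,\, p_1,\, c,\, t,\, h \rangle \subset H^P \rtimes P.
\]
In this group $z \neq 1$. The function $\gamma^{-1}h\gamma$ takes the value $c_k^{\epsilon_\gamma}$ at $1$, and $t$ is supported at $1$. So the relations (\ref{eq:rel}) hold in $\Gamma$, and (b) follows from Proposition \ref{prop:setting}. A $C^\infty$ action has finite stretch and is $C^r$ for every $r$, so by (b) it kills $z$.

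For (a), use Model I and choose a transcendental $\mu$ with $(2\Lambda)^{r+1} < \mu < 2(2\Lambda)^{r+1}$. Let $f \in H^P$ act on each ball $\gamma B$, $\gamma \in P$, by $\gamma f(\gamma)\gamma^{-1}$, and by the identity elsewhere. Together with the action of $P$, this defines an action of $H^P \rtimes P$ on $M_0$ by bijections. The action is faithful. Indeed $f\gamma$ carries $B$ to $\gamma B$, so it can act trivially only if $\gamma = 1$, and then $f = 1$ because $H$ acts faithfully on $B$.

The five generators of $\Gamma$ act by the diffeomorphisms of Section 4, so we have embedded $\Gamma$ in $\Diff^r_c(M_0)$. The maps $p_0,p_1,c$ do not depend on $r$. The derivatives of $h^{\pm 1}$ are bounded by $\exp|W|_1$, and those of $t^{\pm 1}$ by $\exp(|Y|_1\log\mu)$. By Lemma \ref{lm:field} and the choice of $\mu$, the stretch is at most $e^{Cr}$. All supports lie in a compact set independent of $r$. When $\dim M = n \geq 2$, a chart $\R^n \subset M$ therefore transfers the action to $M$, changing the stretch by a bounded factor.

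For the Extension, replace $P$ by the group generated by the affine maps $p_0(x) = x/2$ and $p_1(x) = (x+1)/2$. It is torsion-free and metabelian, and distinct addresses are distinct elements of it. The first paragraph of this proof applies unchanged, and now $\Gamma$ is solvable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:abelian}]
Let $\Gamma_0 \subset \Diff^r_c(\R)$ be the group generated by $p_0,p_1,c,t,h$ in Model II. We enlarge it so that killing $z$ kills every commutator.

Choose a bounded open interval $U$ with $z(U) \cap U = \varnothing$, and a compact interval $U'$ containing $\overline{U}$ in its interior. Choose $q \in \Diff^\infty_c(\R)$ with $q(U') \subset U$. Let $\Omega$ be a bounded open interval containing $U'$ and the supports of $q$ and of the five generators. Finally, let $u$ be a smooth diffeomorphism which is the identity on $\overline{U}$ and off $\Omega$, and which moves every other point toward $U$. Define
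\[
G_r = \langle \Gamma_0,\, q,\, u \rangle .
\]
This group is nonabelian because $z \neq 1$. It embeds in $\Diff^r_c(M)$ for every $M$: if $\dim M = n \geq 2$, let it act on the first factor of an open subset $\R \times S^{n-1} \subset M$.

Let $N$ be the normal closure of $z$ in $G_r$. By (\ref{eq:rel}) and Proposition \ref{prop:setting}, every $C^\infty$ action of $G_r$ on a compact manifold factors through $G_r/N$. It remains to see that this quotient is abelian.

Let $G_0$ be the subgroup generated by the conjugates of $\Gamma_0$ and $q$ by powers of $u$. Its elements have compact support in $\Omega$, and $G_r$ is generated by $G_0$ and $u$. Take $a,b \in G_0$. For large $i$, the map $u^i$ carries their supports into $U'$. So $g = u^{-i}qu^i \in G_0$ carries their supports into $U$. Lemma \ref{lm:trick}(ii), with $f = z$, shows that $[gag^{-1},gbg^{-1}] \in N$, and hence $[a,b] \in N$. Thus the image of $G_0$ in $G_r/N$ is abelian. In particular $a$ and $gag^{-1}$ have the same image. But $gag^{-1}$ is supported in $U$, so it commutes with $u$. Therefore $G_r/N$ is abelian.
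\end{proof}

In a random presentation the switches are already present: they are the first letters of the relators.

\begin{proof}[Proof of Theorem \ref{thm:random}]
Both models have the following feature, for some $d > 0$.
\begin{enumerate}
\item[$(*)$] For arbitrarily large $\ell$, the relators include at least $e^{d\ell}$ words $x_ew_e$ of length at most $\ell$, where each $x_e$ is a letter. Conditionally on all the $w_e$, the $x_e$ are independent, and each is uniform on a set $S_e \subset S$ of at least $2m-1$ letters.
\end{enumerate}
In the density model, let $x_e$ be the first letter of the $e$th word of length $\ell$. In the graph model, choose a spanning tree of $\Theta_i$ made of shortest paths from one vertex. More than $v_i/2$ edges lie outside it. For each such edge $e$, traverse $e$ and return to the start through the tree, and let $x_e$ be the first letter of the label of $e$. These relators have length at most $\ell = \lceil j(2C_0\log v_i + 1) \rceil$. The $w_e$ involve only the labels on the tree and the later letters of the other labels, so they are independent of the $x_e$. Thus $(*)$ holds with $d = 1/(3jC_0)$.

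Suppose that an action $\rho$ takes the same value $f$ on $2m-1$ of the letters. These include a letter and its inverse, so $f^2 = \id$. The remaining letter is the inverse of one of them and also has value $f$. Hence the image of $\rho$ has order at most $2$. So if the image has order greater than $2$, then for some rational $\eta \in (0,1)$,
\begin{equation}\label{eq:spread}
\text{every set of $2m-1$ letters contains $x,x'$ with } \dist(\rho(x),\rho(x')) > 2\eta .
\end{equation}

Fix $M$, $r$, $K$, $\eta$ and $L < e^{dr/n}$, and let $\A'$ consist of the members of $\A(M,r,K,L)$ satisfying (\ref{eq:spread}). Take $\ell$ as in $(*)$, divide $\A'$ into classes by Proposition \ref{prop:count}, and condition on the $w_e$.

Consider one nonempty class and one index $e$. We claim that there is a letter $x \in S_e$ such that no member of the class kills $xw_e$. Otherwise, any member $\rho$ of the class would have $\dist(\rho(xw_e),\id) \leq \eta$ for all $x \in S_e$. This gives
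\[
\dist(\rho(x),\rho(x')) = \dist(\rho(xw_e),\rho(x'w_e)) \leq 2\eta \qquad \text{for all } x,x' \in S_e,
\]
contrary to (\ref{eq:spread}).

If some member of the class kills all the relators, each $x_e$ must avoid the letter provided by the claim. By independence this has probability at most $(1 - \frac{1}{2m})^{e^{d\ell}}$. Summing over the classes, the probability that some member of $\A'$ kills all the relators is at most
\[
\exp\Big(C\,\ell^{\,n+1}L^{\ell n/r} - \frac{e^{d\ell}}{2m}\Big).
\]
This tends to $0$ as $\ell \to \infty$, because $L^{n/r} < e^d$. So the probability is $0$. A countable union, as in the Note of Section 3, proves the bound on the stretch. The statement about $C^\infty$ actions follows by letting $r \to \infty$.
\end{proof}

For the last theorem we replace the random setting by a computable one, in the manner of Shannon's construction of hard Boolean functions by counting.

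\begin{proof}[Proof of Theorem \ref{thm:aspherical}]
Take new generators $p_0,p_1,y_1,\dots,y_{20},z$. For an address $\gamma$ of level $k$, now put
\[
w_\gamma = y_1\gamma\, y_2\gamma \cdots y_{20}\gamma,
\]
a word of length at most $\ell = 40k$. Given a setting $\epsilon$, let $G_\epsilon$ be the group with relators $w_\gamma z^{-\epsilon_\gamma}$.

A cyclic subword of a relator which contains two of the $y_i$ determines the relator and its own position in it. A relator and the inverse of a relator have no letter in common. So a piece of a relator of level $k$ contains at most one $y_i$ and has length at most $2k+2$, while the relator has length at least $20k+20$. The presentation therefore satisfies $C'(1/6)$. No relator is a proper power, so the presentation is aspherical, and $z \neq 1$ by Greendlinger's lemma \cite{ls}.

We now choose $\epsilon$. A \emph{decoder} consists of an integer $D$, a point $x \in \Q^D$, a rational number $\eta > 0$, and a map $P_s \colon \Q^D \to \Q^D$ for each generator $s$. Each $P_s$ is required to be a polynomial map with rational coefficients on each of finitely many disjoint half-open rational cubes, and zero elsewhere. Write $P_{w_\gamma}$ for the composite of these maps along $w_\gamma$. The table of the decoder at level $k$ has entry $1$ at $\gamma$ exactly when $|P_{w_\gamma}(x) - x| > \eta$, in the maximum norm. This table is computable by exact rational arithmetic.

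Encode decoders as binary strings by listing their data. For $k \geq 2$ there are fewer than $2^{2^k}$ strings of length at most $2^{k/2}$. Let the table of $\epsilon$ at level $k$ be the lexicographically first one which is not the table of any decoder with such a string. Put $\epsilon = 0$ at level $1$. Then $\epsilon$ is computable, and the presentation of $G_\epsilon$ is recursive.

Suppose $\rho$ is a $C^\infty$ action of $G_\epsilon$ on a compact manifold $M \subset \R^D$, and $\rho(z)$ moves a point $x_0$. Choose a rational $\eta > 0$ with $|\rho(z)(x_0) - x_0| > 2\eta$. Extend each $\rho(s)$ to a smooth compactly supported map $f_s \colon \R^D \to \R^D$. Let $L \geq 1$ be a common Lipschitz constant for these maps, and fix $r$ with $L^{40D/r} < \sqrt{2}$. For a given level $k$, put
\[
\delta = \frac{\eta}{2(\ell+1)L^\ell}.
\]
Choose a rational point $x$ within $\delta$ of $x_0$. Rounded Taylor polynomials of degree $r-1$, on a grid of mesh comparable to $\delta^{1/r}$, give maps $P_s$ within $\delta$ of $f_s$ everywhere. The resulting decoder has a string of length $O(\delta^{-D/r}\log(1/\delta))$, which is less than $2^{k/2}$ for large $k$.

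Each letter multiplies the previous error by at most $L$ and adds at most $\delta$. Hence
\[
|P_{w_\gamma}(x) - \rho(w_\gamma)(x_0)| \leq (\ell+1)L^\ell\delta = \eta/2 .
\]
Also $|x - x_0| \leq \eta/2$, and $\rho(w_\gamma) = \rho(z)^{\epsilon_\gamma}$. So $|P_{w_\gamma}(x) - x| > \eta$ exactly when $\epsilon_\gamma = 1$. The decoder thus reproduces the table of $\epsilon$ at level $k$, contrary to the choice of that table. We conclude that $z$ acts trivially in every $C^\infty$ action of $G_\epsilon$ on a compact manifold.

Sapir \cite{sapir} proved that every finitely generated group with an aspherical recursive presentation embeds in a group with a finite aspherical presentation. By Davis's reflection trick \cite{davis}, as noted in \cite{sapir}, the latter group embeds in turn in the fundamental group of a closed aspherical $4$-manifold. A faithful smooth action of either group would restrict to a faithful smooth action of $G_\epsilon$. This proves Theorem \ref{thm:aspherical}.
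\end{proof}

\end{document}
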